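# Singular holomorphic foliations by curves: negative Lyapunov exponent beyond hyperbolic singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathscr F$ be a holomorphic foliation on a compact Kähler surface, with singularities reduced by blowing up. Let $T$ be an extremal positive $dd^c$-closed current tangent to $\mathscr F$ such that

- $T$ is not closed;
- the support of $T$ contains no saddle-node.

We prove that $T$ has a Lyapunov exponent, as a limit in probability, and that this exponent is strictly negative. We compute it by a cohomological formula in which every node contributes a correction term.

For completely arbitrary singularities, we show that a foliation without a directed positive closed current has a leaf with hyperbolic holonomy.

As an application, we compute the exponent for foliations of $\mathbb P^2$ with simple non-degenerate singularities, real eigenvalue ratios included.

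**Classification AMS 2020:** Primary 37F75; Secondary 32U40, 37A30, 58J65.

## 1. Introduction

Let $\mathscr F$ be a holomorphic foliation on a compact Kähler surface $(X,\kappa)$, with finite singular set $E$. It is defined by a section $\omega$ of $\Omega^1_X\otimes \mathrm{Nor}(\mathscr F)$, where $\mathrm{Nor}(\mathscr F)$ is the normal bundle. A positive $(1,1)$-current $T$ is *directed* by $\mathscr F$ if $T\wedge\omega=0$. Directed positive $dd^c$-closed currents always exist [BS].

A singular point is *reduced* if $\mathscr F$ is generated there by a vector field with eigenvalues $1$ and $\lambda\notin\mathbb Q_{>0}$. It is then

- *hyperbolic* if $\lambda\notin\mathbb R$;
- a *saddle* if $\lambda<0$;
- a *node* if $\lambda>0$;
- a *saddle-node* if $\lambda=0$.

Every foliation becomes reduced after finitely many blow-ups [Se].

Let $g_P$ be the leafwise Poincaré metric and put $\mu=T\wedge g_P$. When $\mu$ is finite, let $\mathbf P$ be the law of leafwise Brownian motion $\gamma$ with initial distribution $\mu/\|\mu\|$. Let $\mathcal H(\gamma,t)$ be the norm, in the ambient metric, of the derivative of the holonomy along $\gamma|_{[0,t]}$. The *Lyapunov exponent* $\chi(T)$ is the limit of $t^{-1}\log\mathcal H(\gamma,t)$, when it exists. Our starting point is the following result.

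**Theorem 1.1** (Nguyên [N1, N2]). *Suppose that $X$ is projective, that all singularities are hyperbolic, and that $\mathscr F$ is Brody hyperbolic. Let $T$ be an extremal directed positive $dd^c$-closed current giving no mass to invariant curves. Then the limit $\chi(T)$ exists almost surely, and*
$$\chi(T)\,\|\mu\|=-c_1(\mathrm{Nor}(\mathscr F))\smile\{T\}.$$
*If $\mathscr F$ has no directed positive closed current, then $\chi(T)<0$.*

We ask what remains true for other singularities. A new invariant appears at a node $p$. There $\mathscr F$ is generated, in suitable coordinates, by $x\partial_x+\lambda y\partial_y$. The function
$$F_p=\frac{1+\lambda}{2\lambda}\log\big(|x|^{2\lambda}+|y|^2\big)$$
is harmonic along the leaves. Choose a smooth function $k$ with $k(s)=0$ for $s\le-1$, $k(s)=s$ for $s\ge1$, and $k''>0$ in between. For large $R$ put
$$c_p(T)=\int T\wedge k''(F_p+R)\,dF_p\wedge d^cF_p .$$
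This is the Lelong number of $T$ relative to the weight $F_p$. It does not depend on $k$ or $R$, and it is positive exactly when $p\in\operatorname{supp}T$ (Lemma 3.3).

**Theorem 1.2 (Theorem A).** *Let $\mathscr F$ be a reduced foliation on a compact Kähler surface. Let $T$ be an extremal directed positive $dd^c$-closed current which is not closed and whose support contains no saddle-node.*

1. *Almost every leaf is hyperbolic, and $\mu$ is finite.*
2. *As $t\to\infty$, $t^{-1}\log\mathcal H(\gamma,t)$ converges in $\mathbf P$-probability to*
$$\chi(T)=-\frac1{\|\mu\|}\Big(c_1(\mathrm{Nor}(\mathscr F))\smile\{T\}-\sum_{p\ \mathrm{node}}c_p(T)\Big).\tag{1.1}$$
3. *We have $\chi(T)<0$.*

Saddles may be resonant or non-linearizable. The foliation may have invariant curves and other closed currents, and neither projectivity nor Brody hyperbolicity is assumed.

Allowing invariant curves matters because blow-ups create them. Currents lift to the reduced model (Subsection 2.4). Hence Theorem A applies, on that model, to degenerate and dicritical singularities, provided their reduction has no saddle-node. These are the generalized curves of [CLS].

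The second result puts no condition on the singularities.

**Theorem 1.3 (Theorem B).** *Let $\mathscr F$ be any singular holomorphic foliation on a compact Kähler surface, with no nonzero directed positive closed current. Then*

1. *some extremal directed positive $dd^c$-closed current $T$ satisfies $c_1(\mathrm{Nor}(\mathscr F))\smile\{T\}>0$;*
2. *some leaf contains a loop whose holonomy has derivative of modulus less than $1$.*

**Corollary 1.4.** *Let $\mathscr F$ be a foliation of degree $d\ge2$ on $\mathbb P^2$ whose singularities are reduced and are not saddle-nodes. Let $T$ be an extremal directed positive $dd^c$-closed current of mass one which is not closed. Then*
$$\chi(T)=-\frac{d+2-\sum_p c_p(T)}{d-1}<0 .$$
*In particular, $\chi(T)=-\frac{d+2}{d-1}$ if and only if no node lies in $\operatorname{supp}T$.*

These results fall short of a complete theory in two respects. We do not prove the existence of the exponent when a saddle-node lies in the support of $T$. Also, the convergence in Theorem A is in probability, whereas Theorem 1.1 gives almost sure convergence under its stronger hypotheses.

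**Earlier work.** Without singularities, negativity of the exponent is due to Deroin and Kleptsyn [DK], and hyperbolic holonomy on exceptional minimal sets of $\mathbb P^2$ to Bonatti, Langevin and Moussu [BLM]. Touzet [To] studied nonsingular foliations carrying a closed current.

For hyperbolic singularities, see [N1, N2, DDK]. The proof of negativity in [N2] relies on the unique ergodicity theorem of [DNS2]. The vanishing of Lelong numbers at hyperbolic points is proved in [N3], and linearizable non-hyperbolic points are studied by Chen [Ch].

**Method.** We avoid the integrability of the holonomy cocycle, which is the main difficulty in [N1]. It is replaced by the vanishing of the Lelong number at hyperbolic points and saddles, proved with a single superharmonic test function. At a node, we use a holonomy invariant metric instead.

Negativity comes from an inequality between entropy and exponent, an idea that goes back to Ledrappier [Le]. We obtain it by applying Green's formula to the logarithm of the mass of small transversal discs, averaged over many scales. Neither unique ergodicity nor stable manifolds are needed. Theorem B adapts ideas of Sullivan [Su] and of Ghys, Langevin and Walczak [GLW].

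Section 2 fixes the setting, and Section 3 contains the estimates near singular points. Formula (1.1) is proved in Section 4, the Poincaré mass is computed in Section 5, and negativity is proved in Section 6. Section 7 proves Theorem B.

**Notation.** We write $dd^c=\frac i\pi\partial\bar\partial$. On the unit disc $g_P=-dd^c\log(1-|\zeta|^2)$. Brownian motion has generator $\Delta_P$, where $dd^cu=(\Delta_Pu)\,g_P$. The symbols $\lesssim$ and $\approx$ hide constants independent of the large parameters $R$, $D$ and $t$.

## 2. Background

Until the end of Section 6, $\mathscr F$ and $T$ are as in Theorem A. Singular points outside $\operatorname{supp}T$ play no role, and estimates are meant near $\operatorname{supp}T$.

### 2.1. Directed currents and Green's formula

In a flow box with coordinates $(z,t)$ and plaques $V_t=\{t=\mathrm{const}\}$,
$$T=\int h_t\,[V_t]\,d\nu(t),$$
where each $h_t$ is positive and harmonic. For almost every leaf, $h_t$ continues to a positive harmonic function $h$ on the universal cover, unique up to a constant factor. The current $T$ gives no mass to $E$. Conversely, a current of this local form and of finite mass on $X\setminus E$ extends to a $dd^c$-closed current on $X$. See [DNS1] for these facts.

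By extremality, *every bounded measurable function which is constant on leaves is constant almost everywhere.* As $T$ is not closed, $h$ is therefore non-constant on almost every leaf. Such a leaf is hyperbolic.

On the leaves we use the metric and the measure
$$g_0=\kappa/\operatorname{dist}(\cdot,E)^2,\qquad m=T\wedge g_0,$$
with $g_0=\kappa$ if $E$ is empty. Define $\Delta$ and $\nabla$ along the leaves by $dd^cu=(\Delta u)g_0$ and $du\wedge d^cu=|\nabla u|^2g_0$. The measures $\Delta u\,dm$ and $|\nabla u|^2dm$ do not change if $(g_0,m)$ is replaced by $(g_P,\mu)$.

Our test functions are Borel and $C^2$ along leaves, with $u$, $\nabla u$ and $\Delta u$ locally bounded on $X\setminus E$. No transversal continuity is required. If $u$ has compact support in $X\setminus E$, Green's formula on plaques gives
$$\int u\,\Delta G\,dm=\int G\,\Delta^*u\,dm,\qquad \Delta^*u:=\Delta u+2\nabla u\cdot\nabla\log h,\tag{2.1}$$
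and also
$$\int\Delta u\,dm=0.\tag{2.2}$$
Since $dd^cT=0$ on $X$, (2.2) still holds when $u$ is only constant near each point of $E$.

### 2.2. Brownian motion

Let $D_t$ be the leafwise heat semigroup of $g_P$. The heat kernel is symmetric, and holonomy transforms the transversal measures $h_t\,d\nu(t)$ with Jacobian equal to the ratio of the values of $h$. Hence, for $f\ge0$,
$$\int D_tf\,d\mu=\int f\,\frac{D_th}{h}\,d\mu=\int f\,d\mu .$$
The last equality holds because positive harmonic functions on the disc are fixed by $D_t$.

When $\mu$ is finite, $\mathbf P$ is thus stationary. It is ergodic, because the heat kernel is positive and leafwise constant functions are constant. See [Ga, DNS1].

### 2.3. Local models

Call a singular point *ordinary* if it is hyperbolic or a saddle. Near an ordinary point or a node, choose a box $\{|x|<1,\ |y|<1\}$ on a neighbourhood of which $\mathscr F$ is generated by
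$$v=x\partial_x+\lambda(x,y)\,y\partial_y .$$
At a node we take $\lambda$ constant, by Poincaré's linearization theorem. At an ordinary point we shrink the box so that $\lambda$ stays in a compact set disjoint from $[0,\infty)$. In both cases $g_0(v)\approx1$. Put
$$A=-\log|x|,\qquad B=-\log|y|,\qquad \psi=\frac{AB}{A+B}.$$
Extend $\psi$ by continuity to the axes, and by $0$ outside the boxes. Near $E$ we have $\psi\approx-\log\operatorname{dist}(\cdot,E)$.

Off the axes, $A$ and $B$ are harmonic along leaves, with $|\nabla A|\approx|\nabla B|\approx1$. Since $d\log y=\lambda\,d\log x$ along leaves,
$$|\nabla\psi|\lesssim1,\qquad -\Delta\psi=\frac{2|B\nabla A-A\nabla B|^2}{(A+B)^3}\approx\frac{|B-\lambda A|^2}{(A+B)^3}.\tag{2.3}$$

The flow of $v$ starting from a point of the box is defined for complex times of modulus less than $c\psi$. Harnack's inequality and the Schwarz lemma therefore give
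$$|\nabla\log h|\lesssim\frac1{1+\psi},\qquad g_P\lesssim\frac{g_0}{(1+\psi)^2}.\tag{2.4}$$

Fix a smooth function $\theta$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By (2.3) and (2.4), for $D\ge1$,
$$|\Delta\,\theta(\psi/D)|+|\Delta^*\theta(\psi/D)|\lesssim D^{-2}\,\mathbf 1_{\{D\le\psi\le2D\}}.\tag{2.5}$$

### 2.4. Blow-ups

Let $\pi$ be the blow-up of a point, and let $S$ be a directed positive $dd^c$-closed current on the original surface. By the Lelong–Jensen formula [Sk], $\pi^*S$ has finite mass off the exceptional curve. Its trivial extension $S'$ satisfies $dd^cS'\le0$ by [DS]. Since the surface is compact, $dd^cS'=0$. If $S$ is extremal and not closed, so is $S'$. This justifies the remark following Theorem A.

## 3. Preliminary results

### 3.1. Mass near the singularities

**Lemma 3.1.** *For $R\ge1$ we have $m\{\psi\le R\}\lesssim R$. The measure $\mu$ is finite, and $T$ gives no mass to any single leaf.*

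*Proof.* The mass of $T$ in a ball of radius $r$ is $O(r^2)$ by [Sk]. So each dyadic shell around a point of $E$ has bounded $m$-measure, which gives the first claim. Together with (2.4), this shows that $\mu$ is finite.

Suppose that $T$ charges a leaf $L$. By extremality $T=h[L]$, with $h$ harmonic on $L$. Brownian motion on $L$ then has the finite invariant measure $h\,g_P$, so it is recurrent. Hence $h$ is constant and $T$ is closed, a contradiction. ∎

This proves assertion (1) of Theorem A. The next statement says that $T$ has zero Lelong number at ordinary points.

**Proposition 3.2.** *In the box of an ordinary point $p$, we have $m\{\psi\le R\}=o(R)$ as $R\to\infty$.*

*Proof.* Let $\zeta$ be a smooth cut-off function supported in the box and equal to $1$ near $p$. Let $\Sigma$ be the support of $d\zeta$. If $u$ is constant near $p$, then (2.2) applied to $\zeta u$ gives
$$\Big|\int\zeta\,\Delta u\,dm\Big|\lesssim\int_\Sigma(|u|+|\nabla u|)\,dm.\tag{3.1}$$

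Choose a concave $C^2$ function $F$ on $[0,\infty)$ with $F(0)=0$ and $F'(0)=1$, such that $F''<0$ on $[0,1]$ and $F$ is constant on $[2,\infty)$. The function $u_R=R\,F(\psi/R)$ is constant near $p$, satisfies $u_R\le\psi$, and
$$-\Delta u_R=F'(\psi/R)(-\Delta\psi)+R^{-1}|F''(\psi/R)|\,|\nabla\psi|^2\ge0 .$$
Since $\lambda$ stays away from $[0,\infty)$, (2.3) gives $-\Delta\psi\gtrsim(A+B)^{-1}$. Apply (3.1) to $u_R$ and let $R\to\infty$. By Fatou's lemma,
$$\int\frac{\zeta\,dm}{A+B}<\infty .$$
Dominated convergence then yields, for each fixed $K$,
$$m\{A+B\le KR\}=o(R).\tag{3.2}$$

Next apply (3.1) to $w_R=\theta_Ru_R$, where $\theta_R=1-\theta((A+B)/R)$. This function is also constant near $p$, and
$$\Delta w_R=\theta_R\,\Delta u_R+O(R^{-1})\,\mathbf 1_{\{R\le A+B\le2R\}}.$$
The integral of the last term tends to $0$ by (3.2). On $\Sigma$ we have $|w_R|+|\nabla w_R|\lesssim\mathbf 1_{\{A+B\ge R\}}$. Since $T$ does not charge the axes, the right side of (3.1) also tends to $0$. Therefore
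$$\int_{\{\psi\le R,\ A+B\ge2R\}}\zeta\,|\nabla\psi|^2\,dm=o(R).$$

If $\psi\le R$ and $A+B\ge KR$ with $K$ large, one of $A$ and $B$ is much larger than the other. In that case $|\nabla\psi|\gtrsim1$. Combining this with (3.2) finishes the proof. ∎

### 3.2. A metric on the normal bundle

Given a metric on $\mathrm{Nor}(\mathscr F)$ and a transversal coordinate $t$, put $\varphi=\log\|\partial_t\|$. Changing $t$ changes $\varphi$ by a function constant on plaques. So $\nabla\varphi$ and $\Delta\varphi$ are globally defined. The logarithm of the holonomy derivative along a path is the increment of $\varphi$ along that path.

**Lemma 3.3.** *The number $c_p(T)$ is well defined, and positive exactly when $p\in\operatorname{supp}T$. There is a continuous, leafwise smooth metric on $\mathrm{Nor}(\mathscr F)$ over $X\setminus E$ such that:*

- *$|\nabla\varphi|\lesssim1$, and $\nabla\varphi=0$ near the nodes;*
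- *$\Delta\varphi$ is bounded and vanishes near $E$;*
- *$\displaystyle\int\Delta\varphi\,dm=-c_1(\mathrm{Nor}(\mathscr F))\smile\{T\}+\sum_pc_p(T)$.*

*Proof.* Start with a smooth metric on $\mathrm{Nor}(\mathscr F)$ over $X$. In each box we require it to be given by $|\omega_0(\cdot)|$, where $\omega_0=x\,dy-\lambda y\,dx$. Call its weight $\varphi_0$.

Along leaves, $-dd^c\varphi_0$ is the curvature form. Hence
$$\int\Delta\varphi_0\,dm=-c_1(\mathrm{Nor}(\mathscr F))\smile\{T\}.$$
In a box, write locally $\omega_0=e^gdt$. Then $\varphi_0=\operatorname{Re}g$ and $v(g)=\operatorname{div}v$. So $\varphi_0$ is leafwise harmonic there, with bounded gradient.

At a node $p$, the function $|y|\,|x|^{-\lambda}$ is constant on leaves. Up to leafwise constants, both $\varphi_0$ and $F_p$ are therefore equal to $(1+\lambda)\log|x|$. Put
$$\varphi=\varphi_0-\sum_{p\ \mathrm{node}}\zeta_pF_p,$$
where $\zeta_p$ is a cut-off function as in the preceding proof. The first two properties follow.

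The function $\zeta_p\,(k(F_p+R)-R)$ is constant near $p$. It equals $\zeta_pF_p$ where $F_p\ge1-R$. So (2.2) gives
$$\int\Delta(\zeta_pF_p)\,dm=-c_p(T).$$
This proves the third property, and shows that $c_p(T)$ is independent of $k$ and $R$.

Finally, $\nabla F_p$ does not vanish. So $c_p(T)=0$ exactly when $T$ has no mass on $\{|F_p+R|<1\}$ for all large $R$, that is, when $p\notin\operatorname{supp}T$. ∎

We use this metric from now on. Near a node it is $|\omega_0|e^{-F_p}$, so it is invariant under the maps $(x,y)\mapsto(sx,s^\lambda y)$ for $0<s<1$.

### 3.3. An atlas of bounded geometry

**Lemma 3.4.** *There are flow boxes $U_i=\{|z_i|<1,\ |t_i|<1\}$ covering $\operatorname{supp}T\setminus E$ with bounded multiplicity, and a subordinate partition of unity $(\chi_i)$, such that the following hold uniformly.*

- *The coordinates extend to the bidisc of radius $2$. On plaques, $g_0$ is comparable to the Euclidean metric in $z_i$, and $|\nabla\chi_i|+|\Delta\chi_i|\lesssim1$.*
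- *Around each point of $U_i\cap U_j$, the change of coordinates is defined on a ball of fixed radius and has bounded $C^2$ norm.*
- *On the doubled box, $1+\psi$ is comparable to a constant $\psi_i$.*
- *The weight $\varphi_i=\log\|\partial_{t_i}\|$ satisfies $|\varphi_i|\lesssim\psi_i$ near ordinary points, and $|\varphi_i|\lesssim1$ elsewhere.*

*Proof.* Away from $E$, take a finite atlas.

Near a node, cover a compact shell by finitely many flow boxes. Transport them by the maps $(x,y)\mapsto(e^{-n}x,e^{-\lambda n}y)$, which preserve $v$ and the metric.

Near an ordinary point, use the homotheties of ratio $e^{-n}$ instead. The rescaled vector fields converge to the linear part of $v$, so they admit uniform flow boxes on a fixed shell. In the resulting charts $\|\partial_{t_i}\|\approx e^{-2n}$. ∎

## 4. Cohomological formula for the Lyapunov exponent

*Proof of assertion (2) of Theorem A.* Changing the metric on the normal bundle changes $\log\mathcal H(\gamma,t)$ by $u(\gamma(t))-u(\gamma(0))$, for some finite measurable function $u$. By stationarity, this term divided by $t$ tends to $0$ in probability. We may therefore use the metric of Lemma 3.3.

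Itô's formula gives
$$\log\mathcal H(\gamma,t)=\int_0^t\Delta_P\varphi(\gamma(s))\,ds+M_t .$$
Here $M$ is a continuous local martingale with quadratic variation $2\int_0^t|\nabla\varphi|_P^2\,ds$.

The function $\Delta_P\varphi$ is $\mu$-integrable. By the ergodic theorem and Lemma 3.3, the first term divided by $t$ converges to the right side of (1.1). It remains to show that $M_t/t\to0$ in probability.

Fix a large $t$. Let $u$ be equal to $1-\theta(\psi/t)$ in the ordinary boxes, and to $0$ elsewhere. Let $\sigma$ be the first time at which $\gamma$ is in an ordinary box with $\psi\ge2t$. Dynkin's formula and stationarity give
$$\|\mu\|\,\mathbf P(\sigma\le t)\le\int u\,d\mu+t\int|\Delta u|\,dm .$$
The first term tends to $0$ because $\mu$ is finite. The second is $t\cdot t^{-2}\cdot o(t)$, by (2.5) and Proposition 3.2. Hence $\mathbf P(\sigma\le t)\to0$.

The gradient of $\varphi$ is bounded and vanishes near the nodes. Using Proposition 3.2 again,
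$$\mathbf E\big[M_{t\wedge\sigma}^2\big]\le\frac{2t}{\|\mu\|}\int_{\{\psi\le2t\}}|\nabla\varphi|^2\,dm=o(t^2).$$
Chebyshev's inequality completes the proof. ∎

## 5. Cohomological formula for the Poincaré mass

**Proposition 5.1.** *If $g_P\gtrsim(1+\psi)^{-a}g_0$ for some $a>0$, then $\|\mu\|=c_1(\mathrm{Cotan}(\mathscr F))\smile\{T\}$.*

*Proof.* Let $\|\cdot\|_1$ be a smooth metric on the tangent bundle of $\mathscr F$. For a local generator $v$, put $u=\log(\|v\|_P/\|v\|_1)$. This function is globally defined, and $|u|\lesssim\log(2+\psi)$ by (2.4) and the hypothesis.

Along leaves, $dd^cu$ is the difference between $g_P$ and a smooth representative of $c_1(\mathrm{Cotan}(\mathscr F))$. By (2.1), (2.5) and Lemma 3.1,
$$\int\theta(\psi/D)\,\Delta u\,dm=\int u\,\Delta^*\theta(\psi/D)\,dm=O\Big(\frac{\log D}{D}\Big).$$
Letting $D\to\infty$ gives the result. ∎

*Proof of Corollary 1.4.* Let $\kappa$ be the Fubini–Study form. We have $\mathrm{Nor}(\mathscr F)=\mathcal O(d+2)$ and $\mathrm{Cotan}(\mathscr F)=\mathcal O(d-1)$. By Theorem A, it suffices to check the hypothesis of Proposition 5.1. The argument is that of Lins Neto [LN].

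Choose $\|\cdot\|_1$ with $dd^c\log\|v\|_1=(d-1)\kappa$. Put $\rho=-\sum_p\zeta_p\log\|(x,y)\|$, with the cut-off functions supported in the unit balls. Define $\|v\|_2=\|v\|_1/(C+\rho)$. Then
$$dd^c\log\|v\|_2=(d-1)\kappa-\frac{dd^c\rho}{C+\rho}+\frac{d\rho\wedge d^c\rho}{(C+\rho)^2}.$$

Near $E$ we have $-dd^c\rho\ge0$, and $-dd^c\rho+2\,d\rho\wedge d^c\rho\approx g_0$ along leaves. Away from $E$, the first term dominates the second when $C$ is large.

So the leafwise metric $\|\cdot\|_2$ has curvature bounded above by a negative constant. The Ahlfors–Schwarz lemma gives $g_P\gtrsim(1+\psi)^{-2}g_0$. ∎

## 6. Negative Lyapunov exponent

Since $h$ is not constant along almost every leaf, assertion (3) of Theorem A follows from Lemma 3.3 and the next inequality.

**Proposition 6.1.** *There is a constant $\delta\ge0$ such that*
$$\frac12\int|\nabla\log h|^2\,dm\le-\delta\int\Delta\varphi\,dm .$$

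*Proof.* Let $R$ be large. We divide the proof into four steps.

**Step 1: The test functions.** Define a cut-off function $\vartheta$ by

- $\vartheta=\theta(\psi/\varepsilon R)$ in the ordinary boxes;
- $\vartheta=\theta(\psi/R^2)$ in the boxes of nodes;
- $\vartheta=1$ elsewhere.

We only consider charts $U_i$ that meet the support of $\vartheta$. By Lemma 3.4, we can fix $\varepsilon>0$, independent of $R$, so that $|\varphi_i|\le R/4$ on all of them.

By (2.5), Lemma 3.1 and Proposition 3.2,
$$\int_{\operatorname{supp}\vartheta}dm\lesssim R^2,\qquad\int|\Delta^*\vartheta|\,dm=o(1/R),\qquad\int\vartheta\,|\nabla\varphi|^2dm=o(R).\tag{6.1}$$
In the second estimate a node contributes $O(R^{-2})$. In the third it contributes $O(1)$, since $\nabla\varphi$ vanishes near it.

Write $T=\int h^i_t[V_t]\,d\nu_i(t)$ in the doubled chart. For $x\in U_i$ and $-9R/4-1\le s\le-3R/4+1$, put
$$f_i(x,s)=\log\Big(e^{-6R}+\int_{|t-t_i(x)|<e^s}h^i_t(z_i(x))\,d\nu_i(t)\Big).$$
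Up to the added constant, this is the logarithm of the mass of a transversal disc.

The function $f_i$ is nondecreasing in $s$. For fixed $s$, it is the logarithm of a positive harmonic function on each plaque. By Harnack's inequality and Lemma 3.1, the integral is $O(R^2)$. Thus
$$|f_i|\lesssim R,\qquad|\nabla f_i|\lesssim1,\qquad\Delta f_i=-|\nabla f_i|^2.\tag{6.2}$$

Choose a smooth function $\eta_1$ supported in $[-2,-1]$ with $\int\eta_1^2=1$. Put $\eta(\sigma)=R^{-1}\eta_1(\sigma/R)^2$. Then
$$\|\eta'\|_{L^1}\lesssim R^{-1},\qquad\|\eta''\|_{L^1}+\|\eta'^2/\eta\|_{L^1}\lesssim R^{-2}.\tag{6.3}$$
Define
$$G_i(x)=\int\eta(s+\varphi_i(x))\,f_i(x,s)\,ds,\qquad\delta_i(x)=-\int\eta'(s+\varphi_i(x))\,f_i(x,s)\,ds .$$
By (6.2), (6.3) and the monotonicity of $f_i$,
$$|G_i|\lesssim R,\qquad0\le\delta_i\lesssim1,\qquad|\nabla\delta_i|\lesssim R^{-1}.\tag{6.4}$$

**Step 2: The functions $G_i$ almost glue.** Let $x\in U_i\cap U_j$, and write $t_j=g(t_i)$ near $x$. Then $\varphi_i-\varphi_j=\log|g'|$.

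The map $g$ sends the disc of radius $e^s$ around $t_i(x)$ to a domain squeezed between two discs of radii $e^s|g'|\,(1\pm Ce^s)$. The transversals $\{z_i=z_i(x)\}$ and $\{z_j=z_j(x)\}$ meet each of the corresponding plaques at points $O(e^s)$ apart. By Harnack's inequality, the values of $h$ at these two points have ratio $1+O(e^s)$.

Put $\beta=C'e^{-3R/4}$. For $\sigma\in[-2R,-R]$ we obtain
$$f_i(x,\sigma-\varphi_i-\beta)-\beta\le f_j(x,\sigma-\varphi_j)\le f_i(x,\sigma-\varphi_i+\beta)+\beta .$$
Integrating in $\sigma$ and using (6.2) and (6.3) gives
$$|G_i-G_j|+|\delta_i-\delta_j|\lesssim\beta.\tag{6.5}$$

Now apply (2.1) in each chart and sum:
$$\sum_i\int\vartheta\chi_i\,\Delta G_i\,dm=\sum_i\int\chi_iG_i\,\Delta^*\vartheta\,dm+\sum_i\int G_i\big(\vartheta\,\Delta^*\chi_i+2\nabla\vartheta\cdot\nabla\chi_i\big)\,dm .$$
The first sum on the right is $o(1)$, by (6.1) and (6.4).

In the second sum, the expressions in parentheses add up to zero at each point, because $\sum\chi_i=1$. So $G_i$ may be replaced by $G_i-G_j$, for any chart $U_j$ containing the point. By (6.1) and (6.5), this sum is $O(\beta R^2)$. Hence
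$$\sum_i\int\vartheta\chi_i\,\Delta G_i\,dm=o(1).\tag{6.6}$$

**Step 3: A pointwise inequality.** Below, $\eta$ and its derivatives are evaluated at $s+\varphi_i$. By (6.2),
$$\Delta G_i=\int\Big(-\eta\,|\nabla f_i|^2+2\eta'\,\nabla\varphi\cdot\nabla f_i+\eta''\,|\nabla\varphi|^2f_i\Big)\,ds-\delta_i\,\Delta\varphi .$$
The middle term is at most $\frac12\eta|\nabla f_i|^2+2(\eta'^2/\eta)|\nabla\varphi|^2$. So (6.2) and (6.3) give
$$\Delta G_i\le-\frac12\int\eta\,|\nabla f_i|^2\,ds+\frac CR\,|\nabla\varphi|^2-\delta_i\,\Delta\varphi .$$

Put $\delta^R=\sum_i\chi_i\delta_i$. For large $R$ we have $\vartheta=1$ on the support of $\Delta\varphi$. Combining the last inequality with (6.6) and (6.1), we get
$$\frac12\sum_i\int\vartheta\chi_i\Big(\int\eta\,|\nabla f_i|^2\,ds\Big)dm\le-\int\delta^R\,\Delta\varphi\,dm+o(1).\tag{6.7}$$

**Step 4: Passing to the limit.** The functions $\delta^R$ are nonnegative and uniformly bounded. By (6.4) and (6.5), their leafwise gradients tend to $0$ uniformly on compact subsets of $X\setminus E$.

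Along a sequence $R\to\infty$ they converge weakly to a bounded function which is constant on almost every plaque. By extremality, this function is a constant $\delta\ge0$. The right side of (6.7) therefore tends to $-\delta\int\Delta\varphi\,dm$.

For the left side, fix a chart. A covering argument shows that, for $\nu_i$-almost every $t$, the disc of radius $r$ around $t$ has $\nu_i$-measure at least $r^{5/2}$ for all small $r$. Since $\frac52\cdot\frac94<6$, the term $e^{-6R}$ in the definition of $f_i$ becomes negligible.

Apply the Lebesgue–Besicovitch differentiation theorem to $t\mapsto h^i_t(z)$ and $t\mapsto\nabla h^i_t(z)$. For $m$-almost every $x$, it shows that $\nabla f_i(x,s)\to\nabla\log h(x)$ as $R\to\infty$, uniformly in the relevant range of $s$.

Fatou's lemma applied to (6.7) proves the proposition. ∎

The proof of Theorem A is now complete.

## 7. Arbitrary singularities

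In this section $\mathscr F$ is any foliation on $X$ without a nonzero directed positive closed current.

*Proof of assertion (1) of Theorem B.* Let $\mathcal K$ be the compact convex set of directed positive currents of mass one. Let $\Theta$ be the curvature form of a smooth metric on $\mathrm{Nor}(\mathscr F)$.

Suppose that the assertion fails. By the Krein–Milman theorem, $\int\Theta\wedge T\le0$ for every $dd^c$-closed $T\in\mathcal K$. By the minimax theorem, for each $\varepsilon>0$ there is a smooth function $u$ such that
$$\int(\Theta+dd^cu)\wedge S\le\varepsilon\qquad\text{for all }S\in\mathcal K .$$

Give $\mathrm{Nor}(\mathscr F)$ the metric with curvature $\Theta+dd^cu$, and let $D'$ be the $(1,0)$-part of its Chern connection. Scale the metric so that the smooth directed form $\Phi=i\{\omega,\omega\}$ belongs to $\mathcal K$. Stokes' formula gives, as in [De],
$$\|D'\omega\|_{L^2}^2=c\int(\Theta+dd^cu)\wedge\Phi\le c\,\varepsilon,$$
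with $c>0$ a universal constant.

By the Cauchy–Schwarz inequality, $d\Phi$ has mass $O(\sqrt\varepsilon)$. Any cluster value of $\Phi$ as $\varepsilon\to0$ is thus a closed element of $\mathcal K$, a contradiction. ∎

For assertion (2), fix a smooth metric on the normal bundle over $X\setminus E$. For a leafwise path $\gamma$, let $\ell(\gamma)$ be its $\kappa$-length and $H_\gamma$ the derivative of its holonomy.

**Lemma 7.1.** *Suppose that the holonomy of every loop has derivative of modulus $1$. For each compact set $K\subset X\setminus E$ and each $\varepsilon>0$, there is $C$ such that $|\log\|H_\gamma\||\le\varepsilon\,\ell(\gamma)+C$ for all leafwise paths $\gamma$ in $K$.*

*Proof.* Cover $K$ by finitely many flow boxes. The holonomy of $\gamma$ is a composition $g_n\circ\dots\circ g_1$ of transition maps, with $n\lesssim1+\ell(\gamma)$. Each $g_j$ is defined, with bounded distortion, on a disc of fixed radius around the relevant point $t_{j-1}$. Put $a_j=\log|g_j'(t_{j-1})|$. These numbers are uniformly bounded.

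Suppose that the lemma fails. After reversing paths if necessary, we find $\varepsilon'>0$ and arbitrarily long compositions with $\sum a_j\le-2\varepsilon'n$. By Pliss's lemma, a fixed proportion of the indices $j$ satisfy
$$a_{j+1}+\dots+a_l\le-\varepsilon'(l-j)\qquad\text{for all }l>j .$$
For such $j$, summing the distortions shows that $g_l\circ\dots\circ g_{j+1}$ is defined on a disc of fixed radius $r$ around $t_j$. Its derivative there is at most $2e^{-\varepsilon'(l-j)}$.

For large $n$, we can choose two such indices $j<l$, with $l-j$ large, such that $t_j$ and $t_l$ lie in the same transversal at distance less than $r/4$. The composition then maps the disc into a relatively compact subdisc. It has an attracting fixed point, which contradicts the hypothesis. ∎

*Proof of assertion (2) of Theorem B.* Suppose that the assertion fails. Then Lemma 7.1 applies, since a loop can be reversed.

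Let $(W_n)$ be an exhaustion of $X\setminus E$ by relatively compact open sets. For a normal vector $\xi$ at $x\in W_n$, put
$$\|\xi\|_n=\sup_\gamma e^{-\ell(\gamma)/n}\,\|H_\gamma\xi\|,$$
where $\gamma$ runs over leafwise paths in $W_n$ starting at $x$. This is a bounded Borel metric.

The form $T_n=\|\partial_t\|_n^2\,i\,dt\wedge d\bar t$ is a well-defined directed positive current on $W_n$. The logarithm of its density is $(2/n)$-Lipschitz along plaques.

Let $K_0$ be the complement of small open balls centred at the points of $E$. Every leaf meets the interior of $K_0$. Otherwise its closure would lie in one of the closed balls. The squared distance to the centre would then attain its maximum over this closure at a regular point, contradicting strict subharmonicity along the plaque through that point.

Normalize $T_n$ to have mass one on $K_0$. Each point of $X\setminus E$ is joined to the interior of $K_0$ by a finite chain of flow boxes. The Lipschitz bound along this chain shows that the masses of the $T_n$ are locally bounded on $X\setminus E$.

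A cluster value of $(T_n)$ is therefore a nonzero directed positive current on $X\setminus E$. It is closed, because the Lipschitz constants tend to $0$. By Harvey's theorem [Ha], it extends across the finite set $E$ to a closed positive current on $X$. This contradicts the hypothesis. ∎

**Remark 7.2.** Saddle-nodes are excluded from Theorem A because $|\nabla\varphi|$ is unbounded near them, and we have no substitute for the third estimate in (6.1). We do not know whether the exponent always exists in their presence, nor which correction they would contribute to (1.1).
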